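\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\Da}{\widetilde{\Delta}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\rk}{rank}

\title{Heights, duality and ample automorphic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shimura variety, flag bundle, ample cone, $F$-isocrystal, height}
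\subjclass[2020]{14G35, 11G18, 14C20, 14F30, 14M15}

\begin{document}
\begin{abstract}
We show that lattices in an $F$-isocrystal over a complete curve have non-negative heights, and we construct curves dual to these heights. Together, the two results determine the nef cone and the ample cone of automorphic line bundles on the flag bundle of every Shimura variety of Hodge type, modulo an odd prime of hyperspecial level.
\end{abstract}
\maketitle

\section{Introduction}
The Hodge bundle of a family of complex abelian varieties is semipositive. This fails in characteristic $p$: Moret-Bailly's pencil of abelian surfaces \cite{MB} has Hodge bundle $\cO(p)\oplus\cO(-1)$. The determinant of the Hodge bundle does remain nef, and one is led to ask exactly which automorphic bundles keep their positivity modulo $p$.

Let $S$ be the geometric special fiber of a Shimura variety of Hodge type at a prime $p>2$ of hyperspecial level. Let $\Sb$ be a smooth projective toroidal compactification, and let $\Yb\to\Sb$ be the bundle of full flags refining the Hodge filtration. Every character $\lambda$ of a maximal torus gives a line bundle $\cL(\lambda)$ on $\Yb$. The direct images of these line bundles are the usual automorphic vector bundles. The problem is to find the cones of those $\lambda$ for which $\cL(\lambda)$ is nef, or ample.

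For Hilbert modular surfaces this was done by Andreatta and Goren \cite{AG}. For Hilbert and quaternionic varieties of any dimension, Tian and Xiao \cite{TX} obtained necessary conditions from rational curves and conjectured that they are sufficient. Yang proved their conjecture \cite{Y1}, and then solved the problem for unitary Shimura varieties \cite{Y2}. In the remaining types the best general result known to us is a sufficient condition. It comes from the Hasse invariants of Goldring and Koskivirta \cite{GK}, and is due to Brunebarbe, Goldring, Koskivirta and Stroh, and to Alexandre (see \cite{Al}). It requires $\lambda$ to be ``orbitally $p$-close''.

We solve the problem for all Shimura varieties of Hodge type. For the Siegel variety of genus $g$, write $\lambda=(k_1,\dots,k_g)$, where $k_i$ is the exponent of the $i$th graded piece of the flag in the Hodge bundle. The answer is then
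\begin{equation}\label{eq:siegel}
\cL(\lambda)\text{ is nef}\iff k_1\leq k_2\leq\dots\leq k_g\leq p\,k_1,
\end{equation}
and the strict inequalities characterize ampleness up to the boundary. For comparison, an orbitally $p$-close weight with $0<k_1<\dots<k_g$ must satisfy both $k_g\leq(p-1)k_1$ and $k_{g-1}+k_g\leq(p-1)(k_{i+1}-k_i)$ for all $i$. For Hilbert and unitary varieties we get a new proof of Yang's criteria. The general symplectic and orthogonal cases appear to be new.

Everything rests on Theorem~\ref{theo:degree} (a formula for degrees in terms of heights) and Theorem~\ref{theo:duality} (a duality between heights and curves).

In Sect.~\ref{se:heights} we define the height of a lattice in an $F$-isocrystal over a curve. It is non-negative by a limit argument modelled on Tate's construction of canonical heights. A flag gives one height for each node of the affine Dynkin diagram, and these heights determine the degrees of all the $\cL(\lambda)$.

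In Sect.~\ref{se:duality} we determine the constraints that Frobenius imposes on the heights, and we produce curves realizing the extreme cases.

The cones are read off in Sect.~\ref{se:cones}; see Theorem~\ref{theo:cone}. We also treat automorphic vector bundles there, and give examples.

\medskip
We fix the following notation. Let $k=\overline{\mathbb F}_p$. For a perfect $k$-algebra $R$, the ring of Witt vectors is $W(R)$ and its Frobenius is $\sigma$. Let $G\supset B\supset T$ be a reductive group over $\Z_p$, a Borel subgroup and a maximal torus. Let $\Delta$ be the set of simple roots. Over $W(k)$ the adjoint group is a product of simple factors $G_\tau$, which $\sigma$ permutes. The factor $G_\tau$ has Lie algebra $\fg_\tau$, root system $\Sigma_\tau$, highest root $\theta_\tau$ and real cocharacter space $A_\tau$. The set of simple affine roots is
\[
\Da=\Delta\cup\{1-\theta_\tau\}_\tau .
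\]
Those belonging to $G_\tau$ bound the closed fundamental alcove $\mathfrak a_\tau\subset A_\tau$. For $a\in\Da$, we write $v_a$ for the vertex opposite to the wall $a=0$, and $a^\vee$ for the coroot of the linear part of $a$. Thus $v_{1-\theta_\tau}=0$ and $(1-\theta_\tau)^\vee=-\theta_\tau^\vee$.

Let $\mu$ be a dominant minuscule cocharacter, with components $\mu_\tau\in A_\tau$. Let $P\supset B$ be the parabolic subgroup whose roots satisfy $\langle\beta,\mu\rangle\geq0$, and let $L$ be its Levi quotient. A simple root $\alpha$ is \emph{compact} if $\langle\alpha,\mu\rangle=0$, and a factor $\tau$ is \emph{compact} if $\mu_\tau=0$. A non-compact factor has exactly one non-compact simple root $\alpha$, and $\mu_\tau=v_\alpha$.

\section{Flag bundles and heights}\label{se:heights}
\subsection{Shtukas and their flags}
Since $\mathfrak a_\tau-\mu_\tau$ is an alcove containing $0$, there is a unique element $w$ of the Weyl group such that
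\[
\varphi(v)=w\sigma(v-\mu_\tau)
\]
maps $\mathfrak a_\tau$ onto $\mathfrak a_{\sigma\tau}$ for every $\tau$. So $\varphi$ permutes $\Da$, by $a\mapsto a\circ\varphi^{-1}$. Lift $w$ to $\dot w\in G(W(k))$, and put
\[
b=\dot w\,\sigma(\mu(p)),\qquad \varphi(g)=b\,\sigma(g)\,b^{-1}\quad\text{for }g\in G(W(R)[1/p]).
\]
For an affine root $a=\beta+m$, put $x_a(y)=x_\beta(p^my)$, where $x_\beta$ is the root homomorphism. Then $\varphi(x_a(y))=x_{\varphi a}(c\,\sigma(y))$ for a unit $c$ of $W(k)$.

Let $K(R)=G(W(R))$, and let $I(R)\subset K(R)$ be the inverse image of $B(R)$. The group $I(R)$ is generated by $T(W(R))$ and by the $x_a(W(R))$ with $a$ positive inside the alcove. Hence $\varphi(I)=I$.

\begin{defi}
A \emph{shtuka} on a perfect $k$-scheme $X$ is a $G$-torsor $\cE$ over $W(X)$, with an isomorphism $F\colon\sigma^*\cE[1/p]\to\cE[1/p]$, having \'etale locally a frame $e$ in which
\begin{equation}\label{eq:adapted}
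F=g_e\,b\,\sigma,\qquad g_e\in K .
\end{equation}
\end{defi}

The frames satisfying \eqref{eq:adapted} form a torsor under $K\cap\mu(p)^{-1}K\mu(p)$, which is the inverse image of $P$ in $K$. They therefore define a $P$-reduction $\cP$ of $\cE\bmod p$, the \emph{Hodge torsor}.

\begin{defi}
A \emph{flag} is a $B$-reduction $\xi$ of $\cE\bmod p$. It is \emph{adapted} if it is contained in $\cP$. The line bundle associated with $\xi$ and $\lambda\in X^*(T)$ is denoted by $\cL_\xi(\lambda)$.
\end{defi}

The frames of $\cE$ lifting sections of $\xi$ form an $I$-torsor; we call them the frames of $\xi$. Suppose that $\xi$ is adapted. If $e$ is one of its frames and $i\in I$, then $g_{ei}=i^{-1}g_e\varphi(i)$. Hence the frames $e\,g_e$ define a second flag $\xi'$, the \emph{conjugate} of $\xi$. It need not be adapted.

Now let $G$ come from a Shimura datum of Hodge type, and let $\mu$ define the Hodge filtration by $\mathrm{Fil}^i=\bigoplus_{j\geq i}(\text{weight }j)$. Take the level hyperspecial at $p>2$ and sufficiently small away from $p$. Let $S$ be the fiber over $k$ of Kisin's integral model \cite{K10}, and let $\Sb$ be a smooth projective toroidal compactification \cite{MP}. The de Rham bundle, with its tensors and its filtration, gives a $P$-torsor $\cP$ on $\Sb$. We put $\Yb=\cP/B$ and $Y=\Yb|_S$. The tautological flag defines the line bundles $\cL(\lambda)$ on $\Yb$. Since $\dim S=\dim G/P$, we have $\dim Y=\dim G/B$.

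The bundle $\cL(\lambda)$ is ample relative to $\Sb$ if $\langle\lambda,\alpha^\vee\rangle<0$ for all compact $\alpha$. The pull-back of the Hodge line bundle $\omega$ is also of the form $\cL(\lambda)$. We collect the other known facts that we need.

\begin{prop}\label{prop:shimura}
\leavevmode
\begin{enumerate}
\item[(a)] The perfection of $\Sb$ carries a shtuka with Hodge torsor $\cP$.
\item[(b)] Let $(\cE,F)$ be a shtuka on $X$ such that $(\cE[1/p],F)$ is the trivial torsor with Frobenius $b\sigma$. Then it is the pull-back of the shtuka in \textup{(a)} by a morphism $X\to S$.
\item[(c)] The bundle $\omega$ has positive degree on every complete integral curve in $\Sb$ that meets $S$.
\end{enumerate}
\end{prop}
\begin{proof}
Over $S$, the shtuka in (a) is the contravariant Dieudonn\'e crystal with its tensors; see \cite[\S7.2]{XZ}. By \cite[1.3.5, 4.3.7]{MP}, this crystal extends to a logarithmic Dieudonn\'e crystal on the compactified integral model, and the tensors extend and define a $G$-torsor.

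Let $\operatorname{Spf}\mathcal A$ be a small open subset of the $p$-adic completion of that model. Choose a lift of Frobenius raising the boundary coordinates to the $p$th power. It determines a Frobenius-equivariant map $\mathcal A\to W((\mathcal A/p)^{\perf})$, along which we pull back. The logarithmic connection glues these pull-backs. On the dense open set $S$, the map $F$ preserves the tensors, has relative position $\sigma\mu$, and has Hodge torsor $\cP$. The same then holds on $\Sb$, because the Schubert cell of a minuscule cocharacter is closed. This proves (a).

The element $b$ is basic, and the basic locus of $S$ is non-empty \cite{KMS}. A shtuka as in (b) is an $X$-point of the affine Deligne--Lusztig variety of $b$. This variety maps to $S$ compatibly with the shtukas, by \cite[Prop.~1.4.4]{K17} and \cite[Prop.~7.2.4]{XZ}.

Finally, a power of $\omega$ comes from an ample bundle on the minimal compactification, which contains $S$ as an open subset \cite[\S5.2]{MP}. This gives (c).
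\end{proof}

\subsection{Heights of lattices}
By a \emph{perfect curve} we mean the perfection $X$ of a smooth connected projective curve $C$ over $k$. Vector bundles on $X$, and morphisms from $X$ to a variety, descend to one of the Frobenius covers of $C$. Degrees take values in $\Z[1/p]$, and $\sigma^*$ multiplies them by $p$. Nefness of a line bundle can thus be tested on perfect curves. The affine rings of $X$ are Pr\"ufer domains, so their finitely generated torsion-free modules are projective.

Let $\cV$ be obtained by inverting $p$ in a vector bundle over $W(X)$. A \emph{lattice} is a vector bundle $\Lambda\subset\cV$ over $W(X)$ with $\Lambda[1/p]=\cV$. Bhatt and Scholze \cite[Thm.~5.7]{BS} extend the determinant of vector bundles on $X$ to an additive map, with values in $\operatorname{Pic}X$, on perfect complexes over $W(X)$ supported on $X$. So $\deg(\Lambda/\Lambda')$ is defined for lattices $\Lambda'\subset\Lambda$, and is additive in chains. For two arbitrary lattices put
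\[
\delta(\Lambda,\Lambda')=\deg(\Lambda/\Lambda'')-\deg(\Lambda'/\Lambda''),
\]
where $\Lambda''$ is any lattice contained in both. Then $\delta(\Lambda_1,\Lambda_3)=\delta(\Lambda_1,\Lambda_2)+\delta(\Lambda_2,\Lambda_3)$.

\begin{lemm}\label{lemm:chain}
Two lattices $\Lambda'\subset\Lambda$ are joined by a chain of lattices whose successive quotients are vector bundles on $X$. Moreover, there is a constant $c$, depending only on $\Lambda$, such that
\[
\deg(\Lambda/\Lambda')\geq-c\,\ell,
\]
where $\ell$ is the length of $\Lambda/\Lambda'$ at the generic point.
\end{lemm}
\begin{proof}
Put $\Lambda_0=\Lambda$. Given a lattice $\Lambda_i\supset\Lambda'$, let $Q_i$ be the quotient of $\Lambda_i/(p\Lambda_i+\Lambda')$ by its torsion. It is a vector bundle on $X$. The kernel $\Lambda_{i+1}$ of $\Lambda_i\to Q_i$ is a lattice, as one sees in a local basis adapted to this surjection. It contains $p\Lambda_i+\Lambda'$.

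At the generic point $\Lambda_i=p^i\Lambda+\Lambda'$. So for large $i$ the inclusion $\Lambda'\subset\Lambda_i$ is generically an equality. Locally, its determinant divides a power of $p$ in $W(R)$, where $R$ is a domain. As $p$ is prime in $W(R)$, the determinant is a unit times a power of $p$, and that power must be $1$. Hence $\Lambda_i=\Lambda'$ for large $i$.

Choose a line bundle $\mathcal N$ on $X$ such that $(\Lambda/p\Lambda)\otimes\mathcal N$ is globally generated. Multiplication by $p^i$ gives a generically surjective map $\Lambda/p\Lambda\to Q_i$. So $\det(Q_i\otimes\mathcal N)$ has a non-zero section, and $\deg Q_i\geq-\rk Q_i\cdot\deg\mathcal N$. It remains to add these inequalities, since $\sum\rk Q_i=\ell$.
\end{proof}

Suppose now that $\cV$ has an isomorphism $\Phi\colon(\sigma^f)^*\cV\to\cV$, with $f\geq1$. The first part of the lemma shows that $\delta(\Phi\Lambda,\Phi\Lambda')=p^f\delta(\Lambda,\Lambda')$.

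\begin{defi}
The \emph{height} of a lattice $\Lambda$ is
\[
h(\Lambda)=\frac{\delta(\Lambda,\Phi\Lambda)}{p^f-1}.
\]
\end{defi}

\begin{prop}\label{prop:height}
For all lattices $\Lambda,\Lambda'$ in $(\cV,\Phi)$,
\[
\deg(\Lambda/p\Lambda)=0,\qquad h(\Lambda')-h(\Lambda)=\delta(\Lambda,\Lambda'),\qquad h(\Lambda)\geq0 .
\]
\end{prop}
\begin{proof}
Since $\delta(p\Lambda,p\Lambda')=\delta(\Lambda,\Lambda')$, the number $\delta(\Lambda,p\Lambda)$ does not depend on $\Lambda$. Replacing $\Lambda$ by $\Phi\Lambda$ multiplies it by $p^f$, so it is zero. The second identity follows from
\[
\delta(\Lambda',\Phi\Lambda')=\delta(\Lambda',\Lambda)+\delta(\Lambda,\Phi\Lambda)+p^f\delta(\Lambda,\Lambda').
\]

By the first identity, multiplying $\Phi$ by a power of $p$ does not change $h$. So we may assume $\Phi\Lambda\subset\Lambda$, with generic colength $\ell$. Then $\Phi^n\Lambda$ has generic colength $n\ell$ in $\Lambda$, and Lemma~\ref{lemm:chain} gives
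\[
(p^{fn}-1)\,h(\Lambda)=\sum_{i=0}^{n-1}\delta(\Phi^i\Lambda,\Phi^{i+1}\Lambda)=\deg(\Lambda/\Phi^n\Lambda)\geq-c\,n\,\ell .
\]
Letting $n\to\infty$, we get $h(\Lambda)\geq0$.
\end{proof}

\subsection{Degrees of automorphic line bundles}
Let $\xi$ be a flag of a shtuka on a perfect curve. Its \emph{degree} $\nu(\xi)\in X_*(T)_\Q$ is defined by
\[
\deg\cL_\xi(\lambda)=\langle\lambda,\nu(\xi)\rangle .
\]

\begin{theo}\label{theo:degree}
Given a shtuka on a perfect curve, one can attach to each flag $\xi$ rational numbers $H_a(\xi)\geq0$, for $a\in\Da$, with the following properties.
\begin{enumerate}
\item[(i)] $\nu(\xi)=-\sum_{a\in\Da}H_a(\xi)\,a^\vee$.
\item[(ii)] If $a\notin\Delta$, then $H_a(\xi)$ does not depend on $\xi$.
\item[(iii)] If $\xi$ is adapted, then $H_{\varphi a}(\xi')=p\,H_a(\xi)$ for all $a\in\Da$.
\end{enumerate}
\end{theo}
\begin{proof}
Choose $f$ such that $\sigma^f$ is trivial on $X^*(T)$, and put $\Phi=F^f$. Write $\nu=\nu(\xi)$. A character of $G$ over $W(k)$ gives a pair $(\cV,\Phi)$ of rank one. By Proposition~\ref{prop:height} its line bundle has degree $0$. So $\nu=\sum_{\alpha\in\Delta}n_\alpha\alpha^\vee$ with $n_\alpha\in\Q$.

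Let $\cV_\tau$ be the bundle associated with $\cE$ and $\fg_\tau[1/p]$. The map $F\colon\sigma^*\cV_\tau\to\cV_{\sigma\tau}$ commutes with $\Phi$, so that
\begin{equation}\label{eq:hF}
h(F\Lambda)=p\,h(\Lambda)
\end{equation}
for every lattice $\Lambda\subset\cV_\tau$.

For $v\in\mathfrak a_\tau$ and $s\in\mathbb R$, consider the Moy--Prasad lattice \cite{MoP}
\[
\Lambda_{v,s}=\bigoplus_{\beta\in\Sigma_\tau\cup\{0\}}p^{\lceil s-\beta(v)\rceil}\,\fg_{\tau,\beta}.
\]
The operator $x_a(y)-1$ maps $\Lambda_{v,s}$ into $\Lambda_{v,s+a(v)}$ when $a(v)\geq0$. So $\Lambda_{v,s}$ is stable under $I$, and the frames of $\xi$ turn it into a lattice $\Lambda_{v,s}(\xi)\subset\cV_\tau$.

Take two nested lattices of this kind, and filter their quotient by the $\Lambda_{u,t}$, with $u$ fixed in the interior of the alcove. The group $I$ acts on the graded pieces through its quotient $T$. Each piece $p^m\fg_{\tau,\beta}/p^{m+1}\fg_{\tau,\beta}$ thus contributes $\langle\beta,\nu\rangle$ to the degree. By Proposition~\ref{prop:height},
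\[
h(\Lambda_{v,s}(\xi))=h_\tau+\sum_{\beta\in\Sigma_\tau}\lceil s-\beta(v)\rceil\,\langle\beta,\nu\rangle ,
\]
where $h_\tau=h(\Lambda_{0,0}(\xi))$ does not depend on $\xi$. Now $\int_0^1\lceil s-t\rceil\,ds=1-t$, and the roots have sum zero. Hence
\begin{equation}\label{eq:affine}
h_\xi(v)\coloneqq\int_0^1h(\Lambda_{v,s}(\xi))\,ds=h_\tau-\sum_{\beta\in\Sigma_\tau}\beta(v)\langle\beta,\nu\rangle .
\end{equation}
By Proposition~\ref{prop:height} again, this affine function is non-negative on $\mathfrak a_\tau$.

For a root $\alpha\in\Sigma_\tau$, pairing each $\beta$ with its reflection in $\alpha$ gives
\begin{equation}\label{eq:killing}
\sum_{\beta\in\Sigma_\tau}\langle\beta,\alpha^\vee\rangle\,\beta=e_\alpha\,\alpha,
\qquad e_\alpha=\tfrac12\sum_{\beta\in\Sigma_\tau}\langle\beta,\alpha^\vee\rangle^2>0 .
\end{equation}
For $a\in\Da$, let $e_a$ be the number attached in this way to the linear part of $a$, and define
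\[
H_a(\xi)=\frac{h_\xi(v_a)}{e_a\,a(v_a)}\geq0 .
\]
Write $\theta=\theta_\tau=\sum m_\alpha\alpha$. Then $H_{1-\theta}=h_\tau/e_\theta$, which proves (ii). For a simple root $\alpha$ of $G_\tau$ we have $\alpha(v_\alpha)=1/m_\alpha$. So \eqref{eq:affine} and \eqref{eq:killing} give $h_\xi(v_\alpha)=h_\tau-n_\alpha e_\alpha/m_\alpha$, that is,
\[
n_\alpha=\frac{m_\alpha e_\theta}{e_\alpha}\,H_{1-\theta}-H_\alpha(\xi).
\]
By \eqref{eq:killing}, $m_\alpha e_\theta/e_\alpha$ is the coefficient of $\alpha^\vee$ in $\theta^\vee$. This proves (i).

Finally, $b\sigma$ maps $\Lambda_{v,s}$ onto $\Lambda_{\varphi(v),s}$. If $\xi$ is adapted, \eqref{eq:adapted} therefore gives $F\Lambda_{v,s}(\xi)=\Lambda_{\varphi(v),s}(\xi')$. By \eqref{eq:hF}, $h_{\xi'}(\varphi(v))=p\,h_\xi(v)$. The numbers $e_a$ and $a(v_a)$ are invariant under $\varphi$, and (iii) follows.
\end{proof}

\section{Duality for flag bundles}\label{se:duality}
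\subsection{A basis of the space of coroots}
For $\alpha\in\Delta$, let $r(\alpha)\geq0$ be the least integer $r$ such that $\varphi^{r+1}\alpha\in\Delta$. Put
\[
\gamma^\circ_\alpha=-\sum_{j=0}^{r(\alpha)}p^j\,(\varphi^j\alpha)^\vee .
\]
The map $\varphi$ sends the vertex $\mu_\tau$ to the origin of $A_{\sigma\tau}$. So $r(\alpha)=0$ if $\alpha$ is compact. If $\alpha$ is the non-compact simple root of $G_\tau$, then $r(\alpha)$ is the least $r\geq1$ such that $\sigma^r\tau$ is non-compact. Explicitly,
\begin{equation}\label{eq:gamma}
\gamma^\circ_\alpha=
\begin{cases}
-\alpha^\vee&\text{if $\alpha$ is compact},\\[2pt]
p\,\theta_{\sigma\tau}^\vee+p^2\theta_{\sigma^2\tau}^\vee+\dots+p^{r}\theta_{\sigma^r\tau}^\vee-\alpha^\vee&\text{otherwise}.
\end{cases}
\end{equation}

\begin{defi}\label{defi:gamma}
Let $\alpha\in\Delta$ and $r=r(\alpha)$. We call $\alpha$ \emph{exceptional} if $r\geq1$ and the nodes $\alpha$ and $\varphi^r\alpha$ are joined in the affine Dynkin diagram. If $\alpha$ is not exceptional, put $\gamma_\alpha=\gamma_\alpha^\circ$. If it is, let $N$ be the length of its $\varphi$-orbit and put
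\[
\gamma_\alpha=-\sum_{j=r+1-N}^{r}p^j\,(\varphi^j\alpha)^\vee .
\]
\end{defi}

A simple root with coefficient $1$ in the highest root is joined to the affine node only in type $A$. Hence the non-compact simple root of $G_\tau$ is exceptional exactly when the following holds: $G_\tau=\mathrm{PGL}_n$, the root is an end node of the finite diagram, and $\tau$ is the only non-compact factor in its $\sigma$-orbit. In that case the nodes $\varphi^j\alpha$ with $r+1-N\leq j<0$ are compact simple roots, and
\begin{equation}\label{eq:exc}
\gamma_\alpha=\gamma^\circ_\alpha+\sum_{j=r+1-N}^{-1}p^j\,\gamma_{\varphi^j\alpha}.
\end{equation}

Modulo $p$ times the coroot lattice, $\gamma_\alpha^\circ\equiv-\alpha^\vee$. So the $\gamma_\alpha^\circ$ form a basis of the rational span of the coroots. By \eqref{eq:exc}, so do the $\gamma_\alpha$.

\begin{lemm}\label{lemm:basis}
For an adapted flag $\xi$ on a perfect curve, $H_{\varphi^j\alpha}(\xi)=p^jH_\alpha(\xi)$ for all $\alpha\in\Delta$ and $0\leq j\leq r(\alpha)$. Moreover,
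\[
\nu(\xi)=\sum_{\alpha\in\Delta}H_\alpha(\xi)\,\gamma_\alpha^\circ .
\]
\end{lemm}
\begin{proof}
By Theorem~\ref{theo:degree}(ii) and (iii), $H_{\varphi a}(\xi)=pH_a(\xi)$ whenever $\varphi a\notin\Delta$. This gives the first claim. It also shows that $H_a=0$ on every $\varphi$-orbit disjoint from $\Delta$. Each remaining node is $\varphi^j\alpha$ for a unique pair $(\alpha,j)$ with $\alpha\in\Delta$ and $0\leq j\leq r(\alpha)$. The formula now follows from Theorem~\ref{theo:degree}(i).
\end{proof}

\subsection{An inequality for exceptional roots}

\begin{lemm}\label{lemm:exc}
Let $\alpha$ be exceptional, with $r$ and $N$ as above. For an adapted flag $\xi$ on a perfect curve,
\[
H_{\varphi^j\alpha}(\xi)\geq p^j\,H_\alpha(\xi)\qquad(r+1-N\leq j\leq0).
\]
\end{lemm}
\begin{proof}
The factors in the $\sigma$-orbit of the factor $\tau$ of $\alpha$ are all isomorphic to $\mathrm{PGL}_n$. On each of them, $\cE\bmod p$ has a Borel reduction, so it is the projectivization of a vector bundle $E$ of rank $n$. A flag amounts to a full flag of subbundles of $E$, and it can be changed on each factor independently. For a subbundle $U$ put
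\[
d(U)=\deg U-\tfrac{\rk U}{n}\deg E .
\]
Let $a$ be a simple root of the factor, $a_0$ its affine node, and $U$ the member of a flag $\zeta$ corresponding to $a$. Then $d(U)$ is the coefficient of $a^\vee$ in $\nu(\zeta)$, and Theorem~\ref{theo:degree}(i) reads
\begin{equation}\label{eq:typeA}
H_a(\zeta)=H_{a_0}-d(U).
\end{equation}
In particular $H_a(\zeta)$ depends only on $U$. Every subbundle belongs to a full flag, so $d(U)\leq H_{a_0}$ for all subbundles $U$, including $U=E$.

Put $q=p^r$ and $H=H_\alpha(\xi)$. By Lemma~\ref{lemm:basis}, the affine node of $\tau$ has $H_{a_0}=qH$. Identify $G_\tau$ with $\mathrm{PGL}_n$ so that $\alpha$ corresponds to subbundles of rank one. The Hodge torsor is then a line $M\subset E$, with $d(M)=(q-1)H$.

We prove that $H_{\varphi^j\alpha}(\zeta)\geq p^jH$ for \emph{every} flag $\zeta$, by descending induction on $j$. Let $a=\varphi^j\alpha$, and let $U$ be the corresponding member of $\zeta$.

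Suppose first that $a$ belongs to $\tau$ and that $M\not\subset U$. The saturation of $U\oplus M$ in $E$ gives $d(U)+d(M)\leq qH$, so $d(U)\leq H$. By \eqref{eq:typeA},
\[
H_a(\zeta)\geq(q-1)H\geq p^jH .
\]

Otherwise, either $a$ belongs to a compact factor, or $M\subset U$. In both cases we can make $\zeta$ adapted without changing $U$. If $j=0$, then $U=M$ and $H_a(\zeta)=H$. If $j<0$, then Theorem~\ref{theo:degree}(iii) and the induction hypothesis give
\[
p\,H_a(\zeta)=H_{\varphi a}(\zeta')\geq p^{j+1}H. \qedhere
\]
\end{proof}

\subsection{The duality theorem}
A morphism from a perfect curve to $\Yb$ gives a shtuka with an adapted flag, by Proposition~\ref{prop:shimura}(a). We call the degree of this flag the degree of the morphism.

\begin{theo}\label{theo:duality}
\leavevmode
\begin{enumerate}
\item[(a)] For any shtuka on a perfect curve, the degree of an adapted flag is a non-negative linear combination of the $\gamma_\alpha$, $\alpha\in\Delta$.
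\item[(b)] For each $\alpha\in\Delta$, there is a morphism from a perfect curve to $\Yb$ whose image meets $Y$ and whose degree is a positive multiple of $\gamma_\alpha$.
\end{enumerate}
\end{theo}
\begin{proof}
(a) Substitute \eqref{eq:exc} into Lemma~\ref{lemm:basis}. If $\beta=\varphi^j\alpha$ with $\alpha$ exceptional and $r+1-N\leq j<0$, the coefficient of $\gamma_\beta$ becomes $H_\beta(\xi)-p^jH_\alpha(\xi)$. This is non-negative by Lemma~\ref{lemm:exc}. For every other $\beta$ the coefficient is $H_\beta(\xi)\geq0$.

\smallskip
(b) Put $r=r(\alpha)$. \emph{Assume first that $\alpha$ is not exceptional.} Let $\iota_0\colon\mathrm{SL}_2(W(R))\to K(R)$ be the homomorphism attached to $\alpha$, and put $\iota_j=\varphi^j\circ\iota_0$. Up to conjugation by a diagonal matrix, $\iota_j$ is $\sigma^j$ followed by the homomorphism attached to the affine root $\varphi^j\alpha$. In particular $\iota_{r+1}$ takes values in $K$.

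The nodes $\alpha,\varphi\alpha,\dots,\varphi^r\alpha$ are distinct, and no two of them are joined. So the images of $\iota_0,\dots,\iota_r$ commute, and
\[
\iota(x)=\iota_0(x)\,\iota_1(x)\cdots\iota_r(x)
\]
is a homomorphism. Let $J\subset\mathrm{SL}_2(W(R))$ be the subgroup of matrices that are upper triangular modulo $p$. Since $\iota_0(J)\subset I$ and $\varphi(I)=I$, we have $\iota(J)\subset I$.

The quotient of $\mathrm{SL}_2(W(-))$ by $J$ is the perfect curve $X=(\PP^1)^{\perf}$. As $x$ runs through the local sections of the quotient map, the elements $\iota(x)$ are frames of the trivial torsor over $W(X)[1/p]$, well defined up to $I$. They define a $G$-torsor $\cE$ over $W(X)$ with a flag $\xi$. In the frame $\iota(x)$, the Frobenius $b\sigma$ becomes
\[
\iota(x)^{-1}\varphi(\iota(x))\,b\sigma=\iota_0(x)^{-1}\iota_{r+1}(x)\,b\sigma ,
\]
which has the form \eqref{eq:adapted}. So $\cE$ is a shtuka and $\xi$ is adapted. By Proposition~\ref{prop:shimura}(b), they come from a morphism $X\to Y$.

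If $x\in J$ has first diagonal entry $t$ modulo $p$, the image of $\iota(x)$ in $T$ is $\prod_{j=0}^r(\varphi^j\alpha)^\vee(t^{p^j})$. The character $t$ corresponds to $\cO(-1)$ on $\PP^1$. Hence $\nu(\xi)=\gamma_\alpha$.

\smallskip
\emph{Assume now that $\alpha$ is exceptional.} Put $\beta=\varphi^{r+1}\alpha\in\Delta$, and let $P_\beta\supset B$ be the corresponding minimal parabolic subgroup. Consider the tautological flag $\xi$ on the perfection of $\Yb$. Let $Z$ be the closed subset where $\xi$ and $\xi'$ induce the same $P_\beta$-reduction; it is one of the closed flag strata of \cite{GK}.

Locally $Z$ is defined by $\dim G/P_\beta=\dim Y-1$ equations. It meets $Y$: apply Proposition~\ref{prop:shimura}(b) to the shtuka $F=b\sigma$ over $k$, whose standard flag equals its conjugate. So $Z$ contains a complete integral curve meeting $Y$. We restrict to the perfection of its normalization.

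There $\nu(\xi)-\nu(\xi')$ is a multiple of $\beta^\vee$. By Theorem~\ref{theo:degree}(i) and (ii), $H_a(\xi')=H_a(\xi)$ for all $a\neq\beta$. By (iii), $H_{\varphi a}(\xi)=pH_a(\xi)$ whenever $\varphi a\neq\beta$. So $H_a(\xi)$ vanishes outside the orbit of $\alpha$, and
\[
H_{\varphi^j\alpha}(\xi)=p^jH_\alpha(\xi)\qquad(r+1-N\leq j\leq r).
\]
Thus $\nu(\xi)=H_\alpha(\xi)\gamma_\alpha$. This degree is not zero. Indeed, if the curve lies in a fiber of $\Yb\to\Sb$, a relatively ample $\cL(\lambda)$ has positive degree on it. Otherwise $\omega$ does, by Proposition~\ref{prop:shimura}(c).
\end{proof}

When $\alpha$ is not exceptional, Lemma~\ref{lemm:basis} shows that the curve above has $H_\alpha=1$ and $H_\beta=0$ for the other simple roots $\beta$. This is the sense in which the curves are dual to the heights.

\section{Nef and ample automorphic bundles}\label{se:cones}
The rational curves of Theorem~\ref{theo:duality} generalize those of Moret-Bailly \cite{MB} and of Tian and Xiao \cite{TX}, and we use them in the same way to obtain necessary conditions. The difference from earlier work lies in the proof of sufficiency. In \cite{Al,Y1,Y2} one argues by induction on strata, with Hasse invariants and, in Yang's work, correspondences between different Shimura varieties. Here Proposition~\ref{prop:height} applies to each curve directly.

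The closest precedent for this use of heights is the passage from an abelian variety over a function field to its quotient by the positive part of its Lie algebra, as in R\"ossler \cite{Ro} and Yuan \cite{Yu}. That construction offers another route to sufficiency in \eqref{eq:siegel}. Our lattices need not be Dieudonn\'e modules, and this is what allows an arbitrary group.

\subsection{Line bundles}

\begin{theo}\label{theo:cone}
Let $\Yb\to\Sb$ be the flag bundle of a Shimura variety of Hodge type, modulo a prime $p>2$ of hyperspecial level. Let $\lambda\in X^*(T)$, and let $\gamma_\alpha$ be as in Definition~\ref{defi:gamma}.
\begin{enumerate}
\item[(a)] The bundle $\cL(\lambda)$ is nef on $\Yb$ if and only if $\langle\lambda,\gamma_\alpha\rangle\geq0$ for all $\alpha\in\Delta$.
\item[(b)] Let $D\geq0$ be a divisor supported on $\Sb\setminus S$ such that $\omega^{m_0}(-D)$ is ample for some $m_0$. Then $\cL(m\lambda)(-D)$ is ample on $\Yb$ for all large $m$ if and only if $\langle\lambda,\gamma_\alpha\rangle>0$ for all $\alpha\in\Delta$.
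\end{enumerate}
In particular, when $S$ is projective, $\cL(\lambda)$ is ample if and only if $\langle\lambda,\gamma_\alpha\rangle>0$ for all $\alpha\in\Delta$.
\end{theo}
\begin{proof}
Statement (a) is immediate from the two parts of Theorem~\ref{theo:duality}.

For (b), add to $\omega^{m_0}(-D)$ a small rational multiple of a relatively ample automorphic bundle. This gives $\lambda_0\in X^*(T)_\Q$ such that $\cL(\lambda_0)(-D)$ is ample on $\Yb$. If the inequalities for $\lambda$ are strict, then $\cL(m\lambda-\lambda_0)$ is nef for large $m$ by (a). So $\cL(m\lambda)(-D)$ is ample.

Conversely, the curves of Theorem~\ref{theo:duality}(b) are non-constant and do not lie in the boundary. So $D$ has non-negative degree on them. If $\cL(m\lambda)(-D)$ is ample for some $m>0$, it follows that $\langle\lambda,\gamma_\alpha\rangle>0$ for all $\alpha$. When $S$ is projective one takes $D=0$.
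\end{proof}

\subsection{Vector bundles}
A representation $\rho$ of $L$ over $k$ gives an automorphic vector bundle $\cV(\rho)=\cP\times^P\rho$ on $\Sb$.

\begin{coro}\label{coro:vector}
The bundle $\cV(\rho)$ is nef if and only if $\langle\chi,\gamma_\alpha\rangle\geq0$ for every weight $\chi$ of $\rho$ and every non-compact $\alpha\in\Delta$.
\end{coro}
\begin{proof}
Let $\xi$ be an adapted flag on a perfect curve, and let $\beta$ be a compact simple root. The flags with the same $P_\beta$-reduction as $\xi$ are adapted, and their degrees have the form $\nu(\xi)+t\beta^\vee$. They are the sections of a $\PP^1$-bundle, in which a section $\zeta$ has self-intersection $-\langle\beta,\nu(\zeta)\rangle$. By Nagata's theorem \cite{Na}, a ruled surface has a section of self-intersection at most the genus of the base. Frobenius covers all have the same genus. So for any $\varepsilon>0$, one of these flags $\zeta$ satisfies
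\begin{equation}\label{eq:nagata}
\langle\beta,\nu(\zeta)\rangle\geq-\varepsilon/2 .
\end{equation}

Assume the inequalities of the statement. Consider a morphism from a perfect curve to $\Sb$; after a finite cover it lifts to $\Yb$. By Theorem~\ref{theo:degree}, the sum of the coordinates of $\nu(\xi)$ in the simple coroots is bounded above as $\xi$ varies. Choose an adapted $\xi$ for which this sum is within $\varepsilon/4$ of its supremum over adapted flags. Then \eqref{eq:nagata} forces $\langle\beta,\nu(\xi)\rangle\geq-\varepsilon$ for every compact $\beta$.

Let $\chi$ be a weight of $\rho$, and let $\chi^-$ be its antidominant conjugate under the Weyl group of $L$. Then $\chi^-$ is also a weight, so $\cL(\chi^-)$ is nef by Theorem~\ref{theo:cone}. Moreover $\chi-\chi^-$ is a sum of compact simple roots. Hence $\cV(\rho)$ is filtered on the curve by line bundles of degree at least $-c\varepsilon$, with $c$ depending only on $\rho$. Every quotient line bundle therefore has degree at least $-c\varepsilon$. As $\varepsilon$ is arbitrary, $\cV(\rho)$ is nef.

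Conversely, let $\alpha$ be non-compact, and take a curve of degree $\nu\in\Q_{>0}\gamma_\alpha$. Suppose that $\langle\beta,\nu\rangle<0$ for a compact $\beta$. Then \eqref{eq:nagata} gives an adapted flag of degree $\nu-t\gamma_\beta$ with $t>0$. This contradicts Theorem~\ref{theo:duality}(a), since the $\gamma$'s are linearly independent. So $\nu$ is dominant for $L$, and the weight spaces of $\rho$ with $\langle\chi,\nu\rangle\geq0$ span a $B$-stable subspace. If this subspace is proper, then $\cV(\rho)$ has a quotient of negative degree on the curve, and is not nef.
\end{proof}

\subsection{Examples}
We use the standard coordinates $\epsilon_i$ on the classical root systems. Each criterion below is obtained by inserting \eqref{eq:gamma} into Theorem~\ref{theo:cone}.

For a Hilbert--Siegel variety of genus $g$, with $p$ unramified in the totally real field, every factor is non-compact, with $\alpha=2\epsilon_g$ and $\theta=2\epsilon_1$. The bundle of weight $\sum k_{\tau,i}\epsilon_{\tau,i}$ is nef if and only if
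\[
k_{\tau,1}\leq k_{\tau,2}\leq\dots\leq k_{\tau,g}\leq p\,k_{\sigma\tau,1}\qquad\text{for all }\tau .
\]
For $g=1$ this is the cone of \cite{TX,Y1}, and over $\Q$ it is \eqref{eq:siegel}.

For $\mathrm{GSpin}(n,2)$ over $\Q$ with $n\geq3$, one has $\alpha=\epsilon_0-\epsilon_1$ and $\theta=\epsilon_0+\epsilon_1$. The bundle of weight $k_0\epsilon_0-\sum_{i\geq1}a_i\epsilon_i$ is nef if and only if $(a_i)$ is a dominant weight of $\mathrm{Spin}(n)$ and
\[
(p+1)\,a_1\leq(p-1)\,k_0 .
\]

For an absolutely simple adjoint group of real type $\mathrm{SO}^*(2n)$ with $n\geq4$, one has $\alpha=\epsilon_{n-1}+\epsilon_n$ and $\theta=\epsilon_1+\epsilon_2$. The bundle of weight $\sum k_i\epsilon_i$ is nef if and only if
\[
k_1\leq\dots\leq k_n\qquad\text{and}\qquad k_{n-1}+k_n\leq p\,(k_1+k_2).
\]

\begin{thebibliography}{MoP94}

\bibitem[Al25]{Al} T.~Alexandre, \emph{Vanishing results for the coherent cohomology of automorphic vector bundles over the Siegel variety in positive characteristic}, Algebra Number Theory \textbf{19} (2025).

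\bibitem[AG04]{AG} F.~Andreatta and E.~Z.~Goren, \emph{Hilbert modular varieties of low dimension}, in: Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem[BS17]{BS} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017).

\bibitem[GK19]{GK} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019).

\bibitem[Ki10]{K10} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Ki17]{K17} M.~Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem[KMS22]{KMS} M.~Kisin, K.~Madapusi Pera and S.~W.~Shin, \emph{Honda--Tate theory for Shimura varieties}, Duke Math. J. \textbf{171} (2022).

\bibitem[MP19]{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).

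\bibitem[MB81]{MB} L.~Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$}, Ast\'erisque \textbf{86} (1981).

\bibitem[MoP94]{MoP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994).

\bibitem[Na70]{Na} M.~Nagata, \emph{On self-intersection number of a section on a ruled surface}, Nagoya Math. J. \textbf{37} (1970).

\bibitem[R\"o20]{Ro} D.~R\"ossler, \emph{On the group of purely inseparable points of an abelian variety defined over a function field of positive characteristic, II}, Algebra Number Theory \textbf{14} (2020).

\bibitem[TX16]{TX} Y.~Tian and L.~Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compos. Math. \textbf{152} (2016).

\bibitem[XZ17]{XZ} L.~Xiao and X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

\bibitem[Ya23]{Y1} D.~Yang, \emph{Ampleness of automorphic line bundles on $U(2)$ Shimura varieties}, preprint, 2023.

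\bibitem[Ya25]{Y2} D.~Yang, \emph{Positivity of automorphic vector bundles on unitary Shimura varieties}, preprint, 2025.

\bibitem[Yu21]{Yu} X.~Yuan, \emph{Positivity of Hodge bundles of abelian varieties over function fields}, Compos. Math. \textbf{157} (2021).

\end{thebibliography}
\end{document}
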